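\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{a4wide}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Fock}{\mathcal{F}}
\newcommand{\He}{H_{\mathrm e}}
\newcommand{\Der}{\mathfrak{D}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\dR}{\Delta R}
\newcommand{\dP}{\Delta P}
\newcommand{\dF}{\Delta F}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

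\newtheorem{condition}{Condition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Born--Oppenheimer dynamics in the thermodynamic limit]{Born--Oppenheimer dynamics of insulators in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a crystal of quantum nuclei of mass $\ve^{-2}$ coupled to interacting lattice electrons, at positive density and in a box of arbitrary size. We prove that the nuclei follow classical Born--Oppenheimer molecular dynamics, with a mean square error per nucleus of order $\ve$, uniformly in the number of nuclei. This order is optimal. The electrons need a stable spectral gap only along the classical trajectory, and this covers tight-binding insulators with weak interactions. For stiff crystals the estimate extends to times proportional to the side of the box. We thus obtain nonlinear Cauchy--Born elastodynamics from the many-body Schr\"odinger equation, with no relation imposed between the mass and the size. The proof controls the spreading of the nuclei and the excitation of the electrons in one Gr\"onwall argument, following an idea of C\'ardenas for tracer particles in a Bose gas.
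\end{abstract}

\maketitle

{\hypersetup{linkcolor=black}
\tableofcontents}

\section{Introduction}

We consider a crystal whose cells form the discrete torus $\Lambda=(\Z/L\Z)^d$, with $d\geq1$. Each cell $x\in\Lambda$ carries a nuclear displacement $q_x\in\R^n$ and $\nu$ electronic orbitals. The nuclei have mass $\ve^{-2}$, where $0<\ve\leq1$. The state space is
\begin{equation}
\mathscr H:=L^2(\R^{n\Lambda},\d q)\otimes\Fock ,
\end{equation}
where $\Fock$ is the fermionic Fock space over $\ell^2(\Lambda;\C^\nu)$. We write $a_{x,\alpha}$ for the annihilation operators and $|x-y|$ for the sup-distance on $\Lambda$. For an integer $\rho\geq0$, we let $\A(x,\rho)$ be the algebra of even polynomials in the $a_{y,\alpha}$ and $a^*_{y,\alpha}$ with $|y-x|\leq\rho$.

The Born--Oppenheimer approximation \cite{BO} predicts that, for small $\ve$, the electrons stay in their instantaneous ground state and the nuclei move classically, with the electronic ground state energy as their potential. This prediction underlies the molecular dynamics simulation of solids. It is well understood for a molecule, that is, when the number of nuclei is fixed and $\ve\to0$. In a solid the limits come in the opposite order: $\ve$ is a small constant of nature and the number of nuclei is arbitrarily large. Our goal is to justify the approximation with errors that do not depend on $L$, and to follow it up to the scale of continuum mechanics.

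\subsection{The Hamiltonian}
The potentials depend on $q$ through a field $r=\Gamma q\in\R^{m\Lambda}$. We use two choices of the linear map $\Gamma$:
\begin{equation}\label{Gamma}
\Gamma q=q\quad(m=n),\qquad\text{or}\qquad (\Gamma q)_x=\big(q_{x+e_i}-q_x\big)_{i=1}^d\quad(n=d,\ m=d^2).
\end{equation}
In the second case $r$ is the strain. For clamped nuclei the energy is the operator
\begin{equation}
\He(r):=V(r)+W(r),\qquad V(r)=\sum_{x\in\Lambda}V_x(r),\qquad W(r)=\sum_{x\in\Lambda}W_x(r),
\end{equation}
on $\Fock$. The scalar $V$ is the potential between the nuclei. The operator $W$ contains the hopping, the interaction and the chemical potential of the electrons. Both are smooth and of finite range, see Condition \ref{cond H}. Let $Q$ be multiplication by $q$, let $P=-\i\ve\nabla_q$, and let $R=\Gamma Q$. The \textit{microscopic dynamics} is
\begin{equation}\label{micro}
\i\ve\,\partial_t\Psi_t=H\Psi_t,\qquad H:=\tfrac12|P|^2+\He(R).
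\end{equation}

\begin{remark}
Under Condition \ref{cond H}, the operator $\frac12|P|^2+V(R)$ is essentially self-adjoint on the Schwartz space and its unitary group preserves that space \cite{Fujiwara}. By the Dyson series the same is true for $H$, since $W$ is bounded together with all its derivatives. We always take $\Psi_0$ to be a normalized Schwartz function with values in $\Fock$. This justifies every differentiation below.
\end{remark}

\begin{remark}
An example is the Peierls--Hubbard Hamiltonian
\begin{equation}\label{example}
W(r)=\sum_{x,y}\sum_{\alpha,\alpha'}h_{x\alpha,y\alpha'}(r)\,a^*_{x,\alpha}a_{y,\alpha'}+U\sum_x\sum_{\alpha<\alpha'}a^*_{x,\alpha}a_{x,\alpha}a^*_{x,\alpha'}a_{x,\alpha'} ,
\end{equation}
in which the hopping matrix $h(r)$ depends on the nearby nuclei.
\end{remark}

\begin{remark}\label{remark norm}
One cannot expect an approximation of $\Psi_t$ in norm. For $|\Lambda|$ identical molecules that do not interact, the overlap between the true and the approximate state is the $|\Lambda|$-th power of the overlap for one molecule. Unless the approximation is exact, it tends to zero with the volume. We therefore measure errors per cell.
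\end{remark}

\subsection{The Effective Equations}
Let $E(r)$ be the lowest eigenvalue of $\He(r)$, and let $\Omega(r)$ be a normalized eigenvector. For $\Gamma q=q$, the \textit{Born--Oppenheimer equation} is
\begin{equation}\label{BO}
\ddot q_t=-\nabla E(q_t).
\end{equation}
Suppose now that $\Gamma q$ is the strain and that the crystal is translation invariant. For a matrix $F\in\R^{d\times d}$, let $F^\Lambda$ be the constant field with value $F$. The stored energy of the uniformly strained crystal is
\begin{equation}\label{w}
w(F):=\lim_{L\to\infty}w_L(F),\qquad w_L(F):=L^{-d}E(F^\Lambda).
\end{equation}
On length and time scales of order $L$, one expects the displacement to be described by a map $u(\theta,z)\in\R^d$, with $z\in\mathbb T^d=\R^d/\Z^d$, that solves the \textit{Cauchy--Born equation}
\begin{equation}\label{CB}
\partial_\theta^2u=\operatorname{div}w'(\nabla u).
\end{equation}

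\section{Main Results}

\subsection{Discussion of Main Results}
We first state our assumptions. All constants that appear in them are independent of $L$ and $\ve$.

\begin{condition}[Hamiltonian]\label{cond H}
There is an integer $\ell\geq1$ such that $V_x(r)\in\R$ and $W_x(r)=W_x(r)^*\in\A(x,\ell)$ are smooth functions of $(r_y)_{|y-x|\leq\ell}$. Uniformly in $x$ and $r$, the derivatives of $V_x$ of each order $\geq2$ are bounded, and the derivatives of $W_x$ of each order $\geq0$ are bounded in operator norm.
\end{condition}

The localization of an even operator $B$ near $x$ is measured by
\begin{equation}
\|B\|_{x,k}:=\|B\|+\sup_{\rho\geq0}\,(1+\rho)^k\dist\big(B,\A(x,\rho)\big).
\end{equation}
We call $K$ a \textit{local Hamiltonian} if it is a real constant plus a sum of uniformly bounded self-adjoint operators $K_x\in\A(x,\ell)$. Each $\He(r)$ is of this form.

\begin{definition}\label{def stable}
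A local Hamiltonian $K$ is \emph{stable}, with parameters $(g,\kappa,k_0)$, if the following holds.
\begin{enumerate}
\item Its lowest eigenvalue $E$ is simple, with eigenvector $\Omega$, and the rest of the spectrum lies in $[E+g,\infty)$, where $g>0$.
\item For every family of even self-adjoint operators $B_x$ with $B_x\Omega=0$,
\begin{equation}\label{stable}
\sum_xB_x\leq\kappa\,\sup_x\|B_x\|_{x,k_0}\,(K-E).
\end{equation}
\end{enumerate}
\end{definition}

Part (2) holds whenever small perturbations cannot close the gap. This is the first statement of the next proposition. The other two provide examples.

\begin{proposition}[Stable Hamiltonians]\label{prop stable}
Let $K$ be a local Hamiltonian.
\begin{enumerate}
\item Suppose that $K$ satisfies Definition \ref{def stable}(1). Suppose also that $K-\sum_xB_x$ has a simple lowest eigenvalue whenever the $B_x$ are even and self-adjoint with $\|B_x\|_{x,k_0}\leq\eta$. Then $K$ is $(g,1/\eta,k_0)$-stable.
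\item Suppose that $K=\mathrm{const}+\d\Gamma(h)$ is the second quantization of a uniformly bounded one-particle operator $h$ of range $\ell$ with no spectrum in $(-g,g)$. Then $K$ is $(g,\kappa,d+2)$-stable.
\item Suppose that $K$ is $(g,\kappa,k_0)$-stable. There are $s_0,\kappa'>0$ such that $K+\sum_xX_x$ is $(g/2,\kappa',k_0)$-stable for all self-adjoint $X_x\in\A(x,\ell)$ with $\|X_x\|\leq s_0$.
\end{enumerate}
The constants $\kappa$ in \emph{(2)} and $s_0,\kappa'$ in \emph{(3)} do not depend on $L$.
\end{proposition}

Thus \eqref{example} is stable at every $r$ for which $h(r)$ has a gap at zero, provided $|U|$ is below a threshold that depends on the gap but not on $L$. No periodicity of $r$ is needed, and the bands may be topologically nontrivial. Arguments like those behind (2) and (3) are known from the theory of gap stability \cite{BHM,MZ,Hastings,DRS}. We give proofs because we need the precise form \eqref{stable}.

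\begin{condition}[Trajectory]\label{cond traj}
We have $\Gamma q=q$, and $q_t$ solves \eqref{BO} on $[0,T]$. For $t\in[0,T]$, the operator $\He(q_t)$ is $(g,\kappa,k_0)$-stable and $|\dot q_t|_\infty+|\ddot q_t|_\infty\leq C_0$.
\end{condition}

\begin{remark}
Assume that $\He(q_0)$ is stable and that $|\dot q_0|_\infty$ and $|\nabla V(q_0)|_\infty$ are bounded. By Proposition \ref{prop stable}(3), $\He(q)$ is stable on an $\ell^\infty$-ball around $q_0$ whose radius does not depend on $L$. The force is bounded on that ball by the Hellmann--Feynman formula. Hence Condition \ref{cond traj} holds for some $T>0$ independent of $L$. If $\He(q)$ is uniformly stable for all $q$, it holds for every $T$.
\end{remark}

Given a classical path $q_t$, we set $r_t=\Gamma q_t$ and introduce the operators
\begin{equation}
\dR:=R-r_t,\qquad \dP:=P-\dot q_t,\qquad D_t:=\He(r_t)-E(r_t)\geq0 .
\end{equation}
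We write $\langle A\rangle_t=\langle\Psi_t,A\Psi_t\rangle$. The error per cell is
\begin{equation}\label{beta}
\beta(t):=\frac1{|\Lambda|}\big\langle\,|\dR|^2+|\dP|^2+D_t\,\big\rangle_t .
\end{equation}
The natural initial state is a Gaussian wave packet for the nuclei, multiplied by the electronic ground state:
\begin{equation}\label{gaussian}
\Psi_0(q)=\prod_{x\in\Lambda}(\pi\ve)^{-n/4}\exp\Big(-\frac{|q_x-q_{0,x}|^2}{2\ve}+\frac{\i}{\ve}\,\dot q_{0,x}\cdot q_x\Big)\;\Omega(r_0).
\end{equation}
For this state $\beta(0)$ is a constant multiple of $\ve$, and $\dR$ and $\dP$ have mean zero. Our theorems apply to any initial state.

\begin{theorem}\label{thm 1}
Assume Conditions \ref{cond H} and \ref{cond traj}, and let $\Psi_t$ solve \eqref{micro}. There is $C>0$, independent of $L$, $\ve$, $T$ and $\Psi_0$, such that
\begin{equation}\label{thm 1 eq}
\beta(t)\leq Ce^{Ct}\big(\beta(0)+\ve\big),\qquad 0\leq t\leq T.
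\end{equation}
Moreover, for all self-adjoint $O_x\in\A(x,\ell)$ with $\|O_x\|\leq1$,
\begin{equation}\label{electrons}
\frac1{|\Lambda|}\sum_x\big|\langle O_x\rangle_t-\langle\Omega(r_t),O_x\Omega(r_t)\rangle\big|^2\leq C\beta(t).
\end{equation}
\end{theorem}

Theorem \ref{thm 1} locates the nuclei up to $\sqrt\ve$. Their mean positions and velocities are more accurate than that.

\begin{theorem}\label{thm 2}
Under the assumptions of Theorem \ref{thm 1}, the quantity
\[
b(t):=\frac1{|\Lambda|}\Big(\big|\langle Q\rangle_t-q_t\big|_1+\big|\langle P\rangle_t-\dot q_t\big|_1\Big)
\]
satisfies $b(t)\leq Ce^{Ct}\big(b(0)+\beta(0)+\ve\big)$ for $0\leq t\leq T$.
\end{theorem}

To reach times of order $L$, we need the lattice to be mechanically stable.

\begin{condition}[Stiff Crystal]\label{cond stiff}
The field $\Gamma q$ is the strain, and $V_x,W_x$ are the translates of two functions $V_0,W_0$ that do not depend on $L$. There are a bounded, open, convex set $\calK\subset\R^{d\times d}$ and $\lambda>0$ such that, for every $r\in\calK^\Lambda$, the operator $\He(r)$ is $(g,\kappa,k_0)$-stable and
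\begin{equation}\label{stiff}
V(r+\Gamma q)-V(r)-\nabla V(r)\cdot\Gamma q\geq\lambda|\Gamma q|^2\qquad\text{for all }q\in\R^{d\Lambda}.
\end{equation}
\end{condition}

For instance, \eqref{stiff} holds if $\nabla^2V\geq2\lambda$. We show in Lemma \ref{lemma w} that, under Condition \ref{cond stiff}, the limit \eqref{w} exists and is smooth on $\calK$.

\begin{theorem}\label{thm 3}
Assume Conditions \ref{cond H} and \ref{cond stiff} with $\lambda\geq\lambda_*$, where $\lambda_*$ depends only on $d,\nu,\ell,g,\kappa,k_0$ and the bounds on $W$. Let $u$ be a smooth solution of \eqref{CB} on $[0,\Theta]\times\mathbb T^d$ such that $\nabla u$ takes values in $\calK$. Define $\beta$ by \eqref{beta} with the path
\begin{equation}\label{CB path}
q_{t,x}:=L\,u(t/L,x/L).
\end{equation}
For every $\gamma\in(0,2)$ there are $C$ and $L_0$ such that, for all $L\geq L_0$, all $\ve\in(0,1]$ and all $\Psi_0$,
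\begin{equation}\label{thm 3 eq}
\sup_{0\leq t\leq L\Theta}\beta(t)\leq C\big(\beta(0)+\ve+L^{-\gamma}\big).
\end{equation}
The estimate \eqref{electrons} holds on the same time interval.
\end{theorem}

The path \eqref{CB path} has velocity $\partial_\theta u$ and strain $\nabla u+O(1/L)$. So, for the data \eqref{gaussian}, the quantum velocity and strain fields converge in mean square to those of the elastic body as $\ve\to0$ and $L\to\infty$, in any manner.

\begin{remark}[Rates]
For $\Gamma q=q$, the uncertainty principle gives $\beta(t)\geq n\ve$. The power of $\ve$ in \eqref{thm 1 eq} is therefore optimal. If Condition \ref{cond traj} holds for all times, then for the data \eqref{gaussian} the error stays small up to $t=c\log(1/\ve)$, whatever the volume.
\end{remark}

\begin{remark}[The Gap]
In Theorem \ref{thm 1} nothing is assumed about the spectrum of $\He(q)$ away from the classical trajectory. This matters in a large box. There the wave packet \eqref{gaussian} contains, with probability close to one, regions where the nuclei are far from $q_0$, and the gap may close in these regions.

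On the other hand, a gap alone is not sufficient for \eqref{thm 1 eq}. Take $d=n=\nu=1$, $V=0$, $\mathfrak n_x=a_x^*a_x$, and
\[
W(q)=\mathfrak n_0+\sum_x\big((\mathfrak n_x-\mathfrak n_{x+1})^2+\mathfrak n_x\sin q_x\big).
\]
At $q=0$ the vacuum is the ground state and the gap is $1$, so $q_t=0$ solves \eqref{BO}. If we replace the vacuum in \eqref{gaussian} by the filled state, then $\beta(0)=\ve+1/L$. Yet every nucleus feels a force of order one.
\end{remark}

\begin{remark}[Scope]
Our estimates are averages over the cells. They hold cell by cell, in expectation, if the Hamiltonian is translation invariant and the data $(q_0,\dot q_0)$ in \eqref{gaussian} are random with a translation invariant law. We do not prove cell-by-cell bounds in general. Nor do we treat metals, continuum electrons or long-range forces. The inequality \eqref{stiff} is global, and so it excludes fracture and plasticity.
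\end{remark}

\subsubsection*{Our contribution}
The earlier results closest to ours fall into four groups.
\begin{enumerate}
\item For a fixed number of nuclei, the time-dependent Born--Oppenheimer approximation was justified by Hagedorn \cite{Hagedorn}, Hagedorn and Joye \cite{HJ}, Spohn and Teufel \cite{ST}, Panati, Spohn and Teufel \cite{PST}, and Martinez and Sordoni \cite{MS}. These works treat continuum electrons, and several of them give expansions to all orders. Their estimates are in norm and depend on the number of nuclei, as they must by Remark \ref{remark norm}.

\item Bachmann, De Roeck and Fraas \cite{BDF} proved an adiabatic theorem for interacting gapped systems that is uniform in the volume. It was extended to fermions in \cite{MT,Teufel}. These theorems need only a gap and they control each local observable. However, the slow variables are prescribed functions of time. They neither fluctuate nor feel a force.

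\item Golse, Mouhot and Paul \cite{GMP} and Golse and Paul \cite{GP} obtained mean-field and classical limits for scalar potentials by estimating second moments per particle. For finitely many heavy particles coupled to a Bose field, Newton's equation was derived by Deckert, Fr\"ohlich, Pickl and Pizzo \cite{DFPP} and by C\'ardenas \cite{Cardenas}. See also the recent work of Jougla and Leopold \cite{JL} on the Pauli--Fierz model.

\item E and Ming \cite{EM} and Ortner and Theil \cite{OT} derived \eqref{CB} from classical lattice dynamics, under a local stability condition weaker than \eqref{stiff}. E and Lu \cite{EL} proved a static Cauchy--Born rule for a tight-binding model. At positive temperature, hyperbolic limits of interacting particle systems have been obtained under an ergodicity hypothesis \cite{NY} or by adding noise \cite{EO}.
\end{enumerate}
To our knowledge, Theorems \ref{thm 1} and \ref{thm 2} are the first derivation of \eqref{BO} from the Schr\"odinger equation that is uniform in the number of nuclei. We also know of no earlier derivation of \eqref{CB} from a Schr\"odinger equation for both electrons and nuclei. Theorem \ref{thm 3} avoids ergodicity because it concerns states of small internal energy.

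\subsubsection{Idea of the proof}
We start from the key idea of \cite{Cardenas}. There, heavy particles are coupled to a boson field by a term that has a large coefficient and creates excitations. After a Taylor expansion around the classical trajectory, this term is the product of a displacement and a field fluctuation. It is then controlled by propagating the variance of the particles and the number of excitations together. In our problem the analogous part of $H/\ve$ is
\begin{equation}\label{dangerous}
\frac1\ve\sum_j\dR_j\,\big(G_j-\langle G_j\rangle\big),\qquad G_j:=\partial_jW(r_t),
\end{equation}
where $\langle\,\cdot\,\rangle$ is the expectation in $\Omega(r_t)$. Each summand has size $\ve^{-1/2}$, and there are of order $|\Lambda|$ of them.

Two steps of \cite{Cardenas} are not available here. First, interacting electrons have no excitation number that commutes with their fast dynamics. We use the energy $D_t$ instead, and we place \eqref{dangerous} inside a modulated energy, as in the relative entropy method of Dafermos \cite{Dafermos}. Second, $\Omega(r_t)$ does not solve an evolution equation. As a result, the error in the force has size $\sqrt\beta$, while Gr\"onwall's inequality requires size $\beta$. We remove this error with a corrector, namely the quasi-adiabatic generator of Hastings and Wen \cite{HW,BMNS}, which is also the main tool of \cite{BDF}. The commutator of the corrector with \eqref{dangerous} produces a new term, linear in $\dR$. Its ground state expectation is exactly the electronic response in the Hessian $\nabla^2E$, and so it cancels. All that remains is bounded by $\beta+\ve$.

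\subsubsection{Organization of the paper}
Section \ref{sec energy} introduces the modulated energy and states the estimates that it satisfies. Section \ref{sec main} deduces the three theorems. The postponed proofs are in Section \ref{sec force}, for the electronic force, and in Section \ref{sec surface}, for the energy surface $E$. Section \ref{sec stable} proves Proposition \ref{prop stable}.

\subsubsection{Notation}
\begin{itemize}
\item[-] Indices $j,l$ label the components of $r\in\R^{m\Lambda}$. We write $x(j)$ for the cell of $j$, and $\partial_j=\partial/\partial r_j$. The norms $|\cdot|$, $|\cdot|_1$, $|\cdot|_\infty$ are those of $\ell^2$, $\ell^1$, $\ell^\infty$.
\item[-] $A\lesssim B$ means $A\leq CB$, for numbers or for quadratic forms. Constants may depend on those in the Conditions, on decay exponents such as $k$, and in Theorem \ref{thm 3} on $u$ and $\gamma$. They never depend on $L$, $\ve$, $t$ or $\Psi_0$.
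\item[-] A family $(B_j)$ of even operators is \textit{quasi-local} if $\sup_j\|B_j\|_{x(j),k}\lesssim1$ for every $k$. The same term is used for families indexed by cells.
\item[-] $\Der A:=\partial_tA+\frac\i\ve[H,A]$, so that $\frac{\d}{\d t}\langle A\rangle_t=\langle\Der A\rangle_t$.
\end{itemize}

\subsubsection{Fundamental estimates}
We use three standard locality bounds for even operators. Appendix \ref{appendix} derives them from published results.

\medskip
\noindent\textbf{Products and Commutators.} For all $x,y$ and $k$,
\begin{equation}\label{L1}
\|AB\|_{x,k}\lesssim\|A\|_{x,k}\|B\|_{x,k},\qquad
\|[A,B]\|_{x,k}\lesssim\frac{\|A\|_{x,2k}\|B\|_{y,2k}}{(1+|x-y|)^{k}} .
\end{equation}

\noindent\textbf{Local Dynamics.} If $K$ is a local Hamiltonian and $\tau_s(B):=e^{\i sK}Be^{-\i sK}$, then
\begin{equation}\label{L2}
\|\tau_s(B)\|_{x,k}\lesssim(1+|s|)^k\|B\|_{x,k}.
\end{equation}

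\noindent\textbf{Quasi-local Dynamics.} Let $U_0=1$ and $U_s'=\i\sum_xJ_x(s)U_s$, where the $J_x(s)$ are self-adjoint, continuous in $s$, and uniformly quasi-local. For $0\leq s\leq\pi$,
\begin{equation}\label{L3}
\|U_s^*BU_s\|_{x,k}+\|U_sBU_s^*\|_{x,k}\lesssim\|B\|_{x,k}.
\end{equation}

\section{The Modulated Energy}\label{sec energy}

In this section $\Gamma$ is either of the maps \eqref{Gamma}, and $q_t$ is any $C^2$ path such that $\He(r_t)$ is $(g,\kappa,k_0)$-stable. Since the lowest eigenvalue is simple, $E$ is smooth near $r_t$. We measure the failure of Newton's equation by the residual
\begin{equation}
\xi_t:=\ddot q_t+\Gamma^{\mathsf T}\nabla E(r_t).
\end{equation}
The \textit{modulated energy} and the \textit{force error} are the operators
\begin{align}
\calE_t&:=\tfrac12|\dP|^2+\He(R)-E(r_t)-\nabla E(r_t)\cdot\dR,\\
\dF_t&:=\nabla\He(R)-\nabla E(r_t)-\nabla^2E(r_t)\,\dR .
\end{align}

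\begin{lemma}\label{lemma identity}
We have $\Der\calE_t=-\xi_t\cdot\dP+\dot r_t\cdot\dF_t$.
\end{lemma}

\begin{proof}
Write $\calE_t=H-\dot q_t\cdot P+\frac12|\dot q_t|^2-E(r_t)-\nabla E(r_t)\cdot\dR$. Since $\Der H=0$, $\Der P=-\Gamma^{\mathsf T}\nabla\He(R)$ and $\Der\dR=\Gamma\dP$, we obtain
\[
\Der\calE_t=-\ddot q_t\cdot\dP+\dot r_t\cdot\nabla\He(R)-\dot r_t\cdot\nabla E(r_t)-\dot r_t\cdot\nabla^2E(r_t)\dR-\nabla E(r_t)\cdot\Gamma\dP .
\]
The first and last terms add up to $-\xi_t\cdot\dP$.
\end{proof}

The next two propositions are proved in Section \ref{sec force}. In the first one,
\[
\mathcal V_t:=V(R)-V(r_t)-\nabla V(r_t)\cdot\dR .
\]
By Taylor's formula, $\pm\mathcal V_t\lesssim|\dR|^2$.

\begin{proposition}[Coercivity]\label{prop coercive}
There is $\lambda_0$, depending only on $d,m,\nu,\ell,g,\kappa,k_0$ and the bounds on $W$, such that
\begin{equation}\label{coercive}
\pm\Big(\calE_t-\tfrac12|\dP|^2-D_t-\mathcal V_t\Big)\leq\tfrac12D_t+\lambda_0|\dR|^2 .
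\end{equation}
Moreover, \eqref{electrons} holds.
\end{proposition}

The second proposition is the core of the paper. It says that, up to a total time derivative, the force error is of second order.

\begin{proposition}[Force Estimate]\label{prop force}
Let $\psi_t\in\R^{m\Lambda}$ be a $C^1$ path. There is a $C^1$ path of self-adjoint operators $\calA^\psi_t$ on $\Fock$ such that $\|\calA^\psi_t\|\lesssim|\psi_t|_\infty|\Lambda|$ and
\begin{equation}\label{force}
\pm\big(\psi_t\cdot\dF_t+\ve\,\Der\calA^\psi_t\big)\lesssim|\psi_t|_\infty\big(D_t+|\dR|^2\big)+\ve\big(|\dot\psi_t|_\infty+|\psi_t|_\infty|\dot r_t|_\infty\big)|\Lambda| .
\end{equation}
\end{proposition}

Taking $\psi_t=\dot r_t$ gives the inequality on which our main results rest.

\begin{theorem}\label{thm energy}
Let $\calG(t):=|\Lambda|^{-1}\langle\calE_t+\ve\calA_t^{\dot r}\rangle_t$. Then
\begin{align}
\tfrac12\beta+|\Lambda|^{-1}\big\langle\mathcal V_t-(\lambda_0+\tfrac12)|\dR|^2\big\rangle_t-C\ve|\dot r_t|_\infty&\leq\calG\leq C\beta+C\ve|\dot r_t|_\infty,\label{G bounds}\\
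\dot\calG&\leq|\xi_t|_\infty\sqrt{n\beta}+C|\dot r_t|_\infty\,\beta+C\ve\big(|\ddot r_t|_\infty+|\dot r_t|_\infty^2\big).\label{G dot}
\end{align}
\end{theorem}

\begin{proof}
The bounds \eqref{G bounds} follow from \eqref{coercive} and the norm bound on $\calA^{\dot r}_t$. For \eqref{G dot}, combine Lemma \ref{lemma identity} with \eqref{force}, and use $|\xi_t\cdot\langle\dP\rangle_t|\leq|\xi_t|_\infty(n|\Lambda|)^{1/2}\langle|\dP|^2\rangle_t^{1/2}$.
\end{proof}

We also need two facts about the function $E$. They are proved in Section \ref{sec surface}.

\begin{lemma}[Locality]\label{lemma locality}
Let $\He(r)$ be stable. For all $p\geq2$ and all $k$,
\[
|\partial_{j_1}\cdots\partial_{j_p}E(r)|\lesssim\big(1+\operatorname{diam}\{x(j_1),\dots,x(j_p)\}\big)^{-k},
\]
with a constant that depends on $p$ and $k$.
\end{lemma}

\begin{lemma}[Consistency]\label{lemma consistency}
In the setting of Theorem \ref{thm 3}, and for $L$ large, the path \eqref{CB path} satisfies $r_t\in\calK^\Lambda$ and
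\[
|\dot r_t|_\infty\lesssim L^{-1},\qquad|\ddot r_t|_\infty\lesssim L^{-2},\qquad|\xi_t|_\infty\lesssim L^{-1-\gamma/2},\qquad 0\leq t\leq L\Theta .
\]
\end{lemma}

\section{Proof of the Main Results}\label{sec main}

The estimate \eqref{electrons} is part of Proposition \ref{prop coercive}, so it remains to bound $\beta$ and $b$.

\begin{proof}[Proof of Theorem \ref{thm 1}]
Here $r_t=q_t$ and $\xi_t=0$, and $|\dot r_t|_\infty+|\ddot r_t|_\infty\leq C_0$. The modulated energy need not be positive, so we add the mean square displacement of the nuclei to it. Let
\[
\calG_1(t):=\calG(t)+C_1|\Lambda|^{-1}\langle|\dR|^2\rangle_t+C_1\ve .
\]
By \eqref{G bounds}, for $C_1$ large enough we have $\beta+\ve\lesssim\calG_1\lesssim\beta+\ve$. Furthermore,
\[
\Der|\dR|^2=\dR\cdot\dP+\dP\cdot\dR\leq|\dR|^2+|\dP|^2 .
\]
Together with \eqref{G dot}, this gives $\dot\calG_1\lesssim\beta+\ve\lesssim\calG_1$. Gr\"onwall's inequality yields \eqref{thm 1 eq}.
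\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 2}]
We argue by duality. Fix $t_1\in[0,T]$, and let $\psi_t$ solve the linearized equation $\ddot\psi_t=-\nabla^2E(q_t)\psi_t$ with final data
\[
\psi_{t_1}=\operatorname{sgn}\langle\dP\rangle_{t_1},\qquad\dot\psi_{t_1}=-\operatorname{sgn}\langle\dR\rangle_{t_1},
\]
where the signs are taken componentwise. By Lemma \ref{lemma locality}, $\nabla^2E(q_t)$ is uniformly bounded on $\ell^\infty$. Hence $|\psi_t|_\infty+|\dot\psi_t|_\infty\lesssim e^{Ct_1}$ on $[0,t_1]$. Using \eqref{BO} and the symmetry of the Hessian, we find
\[
\Der\big(\psi_t\cdot\dP-\dot\psi_t\cdot\dR\big)=-\psi_t\cdot\big(\nabla\He(Q)-\nabla E(q_t)\big)-\ddot\psi_t\cdot\dR=-\psi_t\cdot\dF_t .
\]
Proposition \ref{prop force} therefore gives
\[
\Big|\frac{\d}{\d t}\big\langle\psi_t\cdot\dP-\dot\psi_t\cdot\dR-\ve\calA^\psi_t\big\rangle_t\Big|\lesssim e^{Ct_1}\big(\beta(t)+\ve\big)|\Lambda| .
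\]
The expectation of $\psi_t\cdot\dP-\dot\psi_t\cdot\dR$ equals $|\Lambda|b(t_1)$ at $t=t_1$, and is $O(e^{Ct_1}|\Lambda|b(0))$ at $t=0$. The corrector contributes $O(\ve e^{Ct_1}|\Lambda|)$ at both ends. We integrate over $[0,t_1]$ and apply \eqref{thm 1 eq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 3}]
Let $\lambda_*=\lambda_0+1$. Since $\dR=\Gamma(Q-q_t)$ and $r_t\in\calK^\Lambda$, the assumption \eqref{stiff} gives $\mathcal V_t\geq\lambda_*|\dR|^2$. Let
\[
\calG_2(t):=\calG(t)+C_2\ve+L^{-\gamma}.
\]
By \eqref{G bounds} and Lemma \ref{lemma consistency}, for $C_2$ large enough $\calG_2$ is bounded above and below by multiples of $\beta+\ve+L^{-\gamma}$. By \eqref{G dot} and the same lemma,
\[
\dot\calG_2\lesssim L^{-1}\big(L^{-\gamma/2}\sqrt\beta+\beta+\ve\big)\lesssim L^{-1}\calG_2 .
\]
Thus $\calG_2(t)\leq e^{Ct/L}\calG_2(0)$, which gives \eqref{thm 3 eq} for $t\leq L\Theta$.
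\end{proof}

\section{Estimates for the Electronic Force}\label{sec force}

\subsection{Spectral Filters}
Let $K$ be a local Hamiltonian that satisfies Definition \ref{def stable}(1). We write $D=K-E$ and $\langle B\rangle=\langle\Omega,B\Omega\rangle$. With the convention $\hat f(\omega)=\int f(s)e^{\i s\omega}\d s$, we fix three real functions that depend only on $g$.
\begin{itemize}
\item[-] $f_0$ is an even Schwartz function such that $\hat f_0(0)=1$ and $\hat f_0$ has compact support in $(-g,g)$.
\item[-] $f_1(s):=\operatorname{sgn}(s)\int_{|s|}^\infty f_0$.
\item[-] $f_2$ is even, $\hat f_2$ is smooth, and $\hat f_2(\omega)=1/|\omega|$ for $|\omega|\geq g$.
\end{itemize}
Each of them satisfies $\int(1+|s|)^k|f(s)|\,\d s<\infty$ for all $k$. For $f_2$, this holds because $\hat f_2\in L^2$ and all derivatives of $\hat f_2$ of positive order are integrable. For an even self-adjoint operator $B$ we define
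\begin{gather*}
\calS(B):=\int f_0(s)\tau_s(B)\,\d s,\qquad\calI(B):=\int f_1(s)\tau_s(B)\,\d s,\\
\calC(B):=\frac12\Big(B-\langle B\rangle-\int f_2(s)\,\tau_s([K,B])\,\d s\Big).
\end{gather*}
The operators $\calS(B)$ and $\calI(B)$ are self-adjoint. Since $f_1$ is odd, $\calI$ vanishes on scalars. By \eqref{L1} and \eqref{L2}, all three maps send quasi-local families to quasi-local families.

\begin{lemma}\label{lemma filters}
The following identities hold.
\begin{enumerate}
\item $B+\i[K,\calI(B)]=\calS(B)$ and $\calS(B)\Omega=\langle B\rangle\Omega$.
\item $\calC(B)+\calC(B)^*=B-\langle B\rangle$ and $\calC(B)\Omega=0$.
\item If $K$ depends smoothly on a parameter, then $\Omega'=\i\,\calI(K')\Omega$ for a suitable choice of phase. Consequently $\langle A\rangle'=\langle A'+\i[A,\calI(K')]\rangle$ for any smooth family of operators $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\i[K,\calI(B)]=\int f_1(s)\,\partial_s\tau_s(B)\,\d s$, and $f_1'=\delta_0-f_0$. The first identity follows by integration by parts. For the second, $\calS(B)\Omega=\hat f_0(D)B\Omega$, and $\hat f_0(D)$ is the projection onto $\Omega$.

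(2) The integral in $\calC(B)$ is anti-self-adjoint, which gives the first identity. It maps $\Omega$ to $\hat f_2(D)DB\Omega=(B-\langle B\rangle)\Omega$, which gives the second.

(3) Let $\Phi=\i\,\calI(K')\Omega$. By (1), $D\Phi=-(K'-\langle K'\rangle)\Omega$. Since $\int f_1=0$, we also have $\langle\Omega,\Phi\rangle=0$. These two equations characterize $\Omega'$ in first-order perturbation theory.
\end{proof}

The next lemma controls terms of the form \eqref{dangerous}.

\begin{lemma}[Linear Response]\label{lemma response}
Let $K$ be stable and let $(B_j)$ be a quasi-local family of self-adjoint operators. For all real $c=(c_j)$ and all $\eta>0$,
\begin{equation}\label{response}
\pm\sum_jc_j\big(B_j-\langle B_j\rangle\big)\leq\eta D+C\eta^{-1}|c|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\calC_j=\calC(B_j)$. For any $\delta>0$, Lemma \ref{lemma filters}(2) gives
\[
\pm c_j(B_j-\langle B_j\rangle)=\pm c_j(\calC_j+\calC_j^*)\leq\delta\,\calC_j^*\calC_j+\delta^{-1}c_j^2 .
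\]
The operators $\calC_j^*\calC_j$ annihilate $\Omega$ and are quasi-local by \eqref{L1}. Each cell carries at most $m$ indices, so \eqref{stable} gives $\sum_j\calC_j^*\calC_j\leq CD$. Take $\delta=\eta/C$.
\end{proof}

The components of $\dR$ are multiplication operators in $q$. We may therefore apply \eqref{response} with $c=\dR$, separately for each $q$.

\subsection{Proof of the Propositions}
We take $K=\He(r_t)$ and usually omit the time variable. Let
\[
G_j:=\partial_jW(r_t),\qquad G_{jl}:=\partial_j\partial_lW(r_t).
\]
These operators are uniformly bounded and belong to $\A(x(j),2\ell)$. Also, $G_{jl}=0$ unless $|x(j)-x(l)|\leq2\ell$. The Hellmann--Feynman formula and Lemma \ref{lemma filters}(3) give, at $r_t$,
\begin{equation}\label{HF}
\partial_jE=\partial_jV+\langle G_j\rangle,\qquad
\partial_j\partial_lE=\partial_j\partial_lV+\big\langle G_{jl}+\i[G_l,\calI(G_j)]\big\rangle .
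\end{equation}
We expand $W$ around the classical configuration:
\begin{equation}\label{taylor}
W(R)=W(r_t)+\sum_l\dR_l\,G_l+\sum_xY_x .
\end{equation}
Here $Y_x$ is the Taylor remainder of $W_x$. For each $q$ it belongs to $\A(x,\ell)$, and
\begin{equation}\label{remainder}
\|Y_x\|\lesssim\sum_{l:\,|x(l)-x|\leq\ell}\dR_l^2,\qquad\text{so that}\qquad\sum_x\|Y_x\|\lesssim|\dR|^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop coercive}]
By \eqref{HF} and \eqref{taylor},
\[
\calE_t-\tfrac12|\dP|^2-D_t-\mathcal V_t=\sum_l\dR_l\big(G_l-\langle G_l\rangle\big)+\sum_xY_x .
\]
Now \eqref{coercive} follows from \eqref{response} with $\eta=1/2$ and from \eqref{remainder}. Neither bound involves $V$.

To prove \eqref{electrons}, apply \eqref{response} to the family $(O_x)$ with $c_x=\langle O_x\rangle_t-\langle O_x\rangle$, and take the expectation in $\Psi_t$. This gives $|c|^2\leq\eta\langle D_t\rangle_t+C\eta^{-1}|c|^2$. Choose $\eta=2C$.
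\end{proof}

\begin{proof}[Proof of Proposition \ref{prop force}]
The corrector is
\[
\calA:=\sum_j\psi_j\,\calI(G_j).
\]
Clearly $\|\calA\|\lesssim|\psi|_\infty|\Lambda|$.

\medskip
\noindent\textsc{Step 1: the cancellation.} We expand $\nabla\He(R)$ to first order and use \eqref{HF}. This gives
\begin{equation}\label{step 1a}
\psi\cdot\dF=\sum_j\psi_j\big(G_j-\langle G_j\rangle\big)+\sum_{j,l}\psi_j\dR_l\Big(G_{jl}-\big\langle G_{jl}+\i[G_l,\calI(G_j)]\big\rangle\Big)+T_1,
\end{equation}
where $T_1$ is the Taylor remainder of $\psi\cdot\nabla\He$. The corrector acts only on $\Fock$, so it commutes with $|P|^2$ and with $V(R)$. By \eqref{taylor},
\begin{equation}\label{step 1b}
\ve\,\Der\calA=\i[K,\calA]+\sum_l\dR_l\,\i[G_l,\calA]+T_2+\ve\,\partial_t\calA,\qquad T_2:=\sum_x\i[Y_x,\calA].
\end{equation}
We add \eqref{step 1a} and \eqref{step 1b}, and use Lemma \ref{lemma filters}(1). The result is
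\begin{equation}\label{key}
\psi\cdot\dF+\ve\,\Der\calA=\sum_j\psi_j\big(\calS(G_j)-\langle G_j\rangle\big)+\sum_l\dR_l\big(B_l-\langle B_l\rangle\big)+T_1+T_2+\ve\,\partial_t\calA,
\end{equation}
where
\[
B_l:=\sum_j\psi_j\big(G_{jl}+\i[G_l,\calI(G_j)]\big).
\]

\noindent\textsc{Step 2: the two sums.} The operators $\calS(G_j)-\langle G_j\rangle$ are self-adjoint and quasi-local, and they annihilate $\Omega$. By \eqref{stable}, the first sum in \eqref{key} lies between $\pm C|\psi|_\infty D_t$.

The commutator bound in \eqref{L1} is summable over $j$ for $k>d$. Hence $\|B_l\|_{x(l),k}\lesssim|\psi|_\infty$ for every $k$. We apply Lemma \ref{lemma response} to $B_l/|\psi|_\infty$ with $\eta=1$. It shows that the second sum lies between $\pm C|\psi|_\infty(D_t+|\dR|^2)$.

\medskip
\noindent\textsc{Step 3: the Taylor remainders.} We fix $q$ and estimate operator norms on $\Fock$. The third derivatives of $V_x$ and $W_x$ are bounded and have finite range, so $\|T_1\|\lesssim|\psi|_\infty|\dR|^2$. Since $Y_x\in\A(x,\ell)$, we have $\|Y_x\|_{x,k}\lesssim\|Y_x\|$. Then \eqref{L1} gives $\|[Y_x,\calA]\|\lesssim|\psi|_\infty\|Y_x\|$, and \eqref{remainder} gives $\|T_2\|\lesssim|\psi|_\infty|\dR|^2$.

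\medskip
\noindent\textsc{Step 4: the time derivative.} When $K$ and $B$ depend on a parameter, Duhamel's formula reads
\begin{equation}\label{duhamel}
\big(\tau_s(B)\big)'=\tau_s(B')+\i\int_0^s\big[\tau_{s'}(K'),\tau_s(B)\big]\,\d s' .
\end{equation}
We use it with $B=G_j$. Here $\partial_tK$ is a scalar plus $\sum_l\dot r_lG_l$, and $\|\partial_tG_j\|\lesssim|\dot r|_\infty$. By \eqref{L1} and \eqref{L2}, we get $\|\partial_t\tau_s(G_j)\|\lesssim|\dot r|_\infty(1+|s|)^{C}$. Integrating against $f_1$ gives $\|\partial_t\calI(G_j)\|\lesssim|\dot r|_\infty$, and so
\[
\|\partial_t\calA\|\lesssim\big(|\dot\psi|_\infty+|\psi|_\infty|\dot r|_\infty\big)|\Lambda| .
\]
Inserting Steps 2--4 into \eqref{key} proves \eqref{force}.
\end{proof}

\section{The Born--Oppenheimer Surface}\label{sec surface}

\begin{proof}[Proof of Lemma \ref{lemma locality}]
The claim is clear for $V$ in place of $E$. By \eqref{HF}, it remains to treat $\partial_{j_p}\cdots\partial_{j_2}\langle G_{j_1}\rangle$. Since $\hat f_0$ has compact support in $(-g,g)$, Lemma \ref{lemma filters}(3) holds in a neighbourhood of $r$ and may be differentiated.

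We claim that this derivative is a finite sum of terms $\int\langle M\rangle\,\d\mu(s_1,\dots,s_h)$ of the following form. The operator $M$ is an iterated commutator of
\[
\tau_{s_1}(\partial^{I_1}W),\ \dots,\ \tau_{s_h}(\partial^{I_h}W),
\]
where $I_1,\dots,I_h$ is a partition of the list $j_1,\dots,j_p$. The complex measure $\mu$ has finite moments of all orders and does not depend on $r$ or $L$. The claim follows by induction on $p$, starting from $p=1$. A new derivative $\partial_l$ can act in three ways. It can fall on some $\partial^{I}W$. It can fall on some $\tau_s$, and then \eqref{duhamel} inserts a commutator with $\tau_{s'}(G_l)$. Or it can fall on the state, and then Lemma \ref{lemma filters}(3) replaces $M$ by $\i\int f_1(s)[M,\tau_s(G_l)]\,\d s$. In each case the form is preserved.

Every such $M$ is uniformly bounded. Let $\rho$ be the diameter in the statement, and assume $\rho>10p\ell$. The cells $x(j_i)$ split into two nonempty groups at distance at least $\rho/p$ from each other. A factor $\partial^IW$ vanishes unless its cells are within $2\ell$ of each other, so each nonzero factor belongs to one of the groups. We replace each evolved factor by its best approximation in a ball of radius $\lfloor\rho/(3p)\rfloor$ around one of its cells. By \eqref{L2}, this changes $M$ by at most $C(1+\max_i|s_i|)^k\rho^{-k}$. After the replacement, the factors of one group commute with those of the other, so the iterated commutator vanishes. Integrating against $|\mu|$ finishes the proof.
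\end{proof}

\begin{lemma}[Stored Energy]\label{lemma w}
Assume Conditions \ref{cond H} and \ref{cond stiff}. The limit \eqref{w} exists and is smooth on $\calK$. For every $\gamma\in(0,2)$, we have $|w_L''-w''|\lesssim L^{-\gamma/2}$ uniformly on compact subsets of $\calK$.
\end{lemma}

\begin{proof}
Let $F\in\calK$. Cut the torus of side $LL'$ into cubes of side $L$, and cut the torus of side $L$ open into one such cube. In both cases, delete the terms $V_x+W_x$ that are not contained in a single cube. This removes $O(L^{d-1})$ bounded terms per cube. Even operators in different cubes act on different tensor factors of $\Fock$, so their lowest eigenvalues add. It follows that $|w_{LL'}(F)-w_L(F)|\lesssim1/L$. Exchanging $L$ and $L'$ shows that $w_L$ is a Cauchy sequence, and that $|w_L-w|\lesssim1/L$ on $\calK$.

By Lemma \ref{lemma locality}, the derivatives of $w_L$ of each order $p\geq2$ are bounded on $\calK$, uniformly in $L$. Hence $w$ is smooth and obeys the same bounds. Interpolation between $C^0$ and $C^p$ gives $|w_L''-w''|\lesssim L^{-(1-2/p)}$ on compact subsets. We take $p$ large.
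\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma consistency}]
The range of $\nabla u$ is a compact subset of $\calK$, and $r_{t,x}=\nabla u(t/L,x/L)+O(1/L)$. So $r_t\in\calK^\Lambda$ for large $L$. The bounds on $\dot r_t$ and $\ddot r_t$ follow from \eqref{CB path}.

Fix $t$ and $x$, and write $r=r_t$. We evaluate all derivatives of $u$ at $(t/L,x/L)$ and set $F=\nabla u$. For every cell $y$,
\begin{equation}\label{smooth}
|r_y-F|\lesssim\frac{1+|y-x|}{L},\qquad\Big|r_y-r_{y-e_i}-\frac1L\partial_i\nabla u\Big|\lesssim\frac{1+|y-x|}{L^2}.
\end{equation}
Let $\sigma_x(r)=\nabla_{r_x}E(r)\in\R^{d\times d}$. Then
\[
-\big(\Gamma^{\mathsf T}\nabla E(r)\big)_x=\sum_{i=1}^d\big(\sigma_x(r)-\sigma_{x-e_i}(r)\big)e_i .
\]
By translation invariance, $\sigma_{x-e_i}(r)=\sigma_x(\tilde r)$, where $\tilde r_y=r_{y-e_i}$. Therefore
\[
\sigma_x(r)-\sigma_{x-e_i}(r)=\int_0^1\sum_y\nabla_{r_x}\nabla_{r_y}E\big(sr+(1-s)\tilde r\big)\,(r_y-r_{y-e_i})\,\d s .
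\]
We first replace $r_y-r_{y-e_i}$ by $L^{-1}\partial_i\nabla u$. By \eqref{smooth} and Lemma \ref{lemma locality} with $p=2$, the error is $O(L^{-2})$. We then replace the argument of the Hessian by $F^\Lambda$. The segment between the two arguments lies in the convex set $\calK^\Lambda$. By \eqref{smooth} and Lemma \ref{lemma locality} with $p=3$, the error is again $O(L^{-2})$. Finally, translation invariance gives $\sum_y\nabla_{r_x}\nabla_{r_y}E(F^\Lambda)=w_L''(F)$. With Lemma \ref{lemma w}, we obtain
\[
-\big(\Gamma^{\mathsf T}\nabla E(r)\big)_x=\frac1L\sum_{i=1}^d\big(w_L''(F)\,\partial_i\nabla u\big)e_i+O(L^{-2})=\frac1L\operatorname{div}w'(\nabla u)+O(L^{-1-\gamma/2}).
\]
Since $\ddot q_{t,x}=L^{-1}\partial_\theta^2u$, the bound on $\xi_t$ follows from \eqref{CB}.
\end{proof}

\section{Stable Hamiltonians}\label{sec stable}

We prove the three parts of Proposition \ref{prop stable} in turn.

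\begin{proof}[Proof of \emph{(1)}]
Let $B_x\Omega=0$ and $\|B_x\|_{x,k_0}\leq\eta$. For $s\in[0,1]$, the operator $K-s\sum_xB_x$ has $E$ as an eigenvalue. The set of $s$ for which $E$ is the lowest eigenvalue is closed and contains $0$. It is also open in $[0,1]$, because the lowest eigenvalue is simple and eigenvalues are continuous. Hence it contains $1$, which means that $\sum_xB_x\leq K-E$.
\end{proof}

For (2), we first treat product states.

\begin{lemma}\label{lemma product}
Let $\Omega_0$ be a state in which each orbital is either empty or filled. Let $\calN_0$ count the orbitals whose occupation differs from that in $\Omega_0$. If the $B_x$ are even and self-adjoint and $B_x\Omega_0=0$, then $\sum_xB_x\lesssim\sup_x\|B_x\|_{x,d+2}\,\calN_0$.
\end{lemma}

\begin{proof}
We may assume that the supremum is $1$. Fix $x$. Let $\calN_{x,\rho}$ be the part of $\calN_0$ in the ball of radius $\rho$ around $x$, and let $p_\rho$ be the projection onto its kernel. Choose a self-adjoint $B'_\rho\in\A(x,\rho)$ with
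\[
\|B_x-B'_\rho\|=\dist(B_x,\A(x,\rho))=:\eta_\rho\leq(1+\rho)^{-d-2}.
\]
The projection $p_\rho$ has rank one on the Fock space of the ball. Hence $\|B'_\rho p_\rho\|=\|B'_\rho\Omega_0\|\leq\eta_\rho$. So $B''_\rho:=(1-p_\rho)B'_\rho(1-p_\rho)$ satisfies $\|B_x-B''_\rho\|\leq3\eta_\rho$, and it equals $B_x$ for large $\rho$. Set $B''_{-1}=0$. The self-adjoint operator $B''_\rho-B''_{\rho-1}$ vanishes on the range of $p_\rho$, and $1-p_\rho\leq\calN_{x,\rho}$. Therefore
\[
B_x=\sum_{\rho\geq0}(B''_\rho-B''_{\rho-1})\lesssim\sum_{\rho\geq0}(1+\rho)^{-d-2}\calN_{x,\rho}.
\]
Now sum over $x$ and use $\sum_x\calN_{x,\rho}\leq(2\rho+1)^d\calN_0$.
\end{proof}

\begin{proof}[Proof of \emph{(2)}]
Let $\Pi$ be the spectral projection of $h$ for $(-\infty,0)$. The ground state $\Omega$ is the Slater determinant of $\Pi$. We have $K-E\geq g\calN$, where $\calN$ counts the particles in $\operatorname{Ran}(1-\Pi)$ and the holes in $\operatorname{Ran}\Pi$. This gives the gap. By the Combes--Thomas estimate \cite{CT}, $|\Pi(x,y)|\lesssim e^{-c|x-y|}$.

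To reduce to a product state we double the system, as in \cite{Hastings}. Add a second copy of the orbitals, in the Slater determinant $\tilde\Omega$ of $1-\Pi$, with excitation number $\tilde\calN$. On $\ell^2(\Lambda;\C^\nu)\otimes\C^2$, consider the projection
\[
J=\Pi\otimes\frac12\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\]
The unitary $e^{\i\pi J}=1-2J$ exchanges the two copies on $\operatorname{Ran}\Pi$ and is the identity on $\operatorname{Ran}(1-\Pi)$. So it conjugates $\Pi\oplus(1-\Pi)$ to $0\oplus1$. Let $U$ be its second quantization. Up to a phase, $U$ maps $\Omega\otimes\tilde\Omega$ to the state $\Omega_0$ in which the first copy is empty and the second is filled. Also, $U(\calN+\tilde\calN)U^*=\calN_0$. The generator of $U$ is quadratic with an exponentially decaying kernel, so \eqref{L3} applies.

Let $B_x\Omega=0$. The operators $U(B_x\otimes1)U^*$ annihilate $\Omega_0$. Lemma \ref{lemma product} and \eqref{L3} give
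\[
\sum_xB_x\otimes1\lesssim\sup_x\|B_x\|_{x,d+2}\,(\calN+\tilde\calN).
\]
We take the partial expectation in $\tilde\Omega$, which removes $\tilde\calN$, and use $g\calN\leq K-E$.
\end{proof}

\begin{proof}[Proof of \emph{(3)}]
We follow the strategy of \cite{BHM,MZ}. Normalize $\|X_x\|\leq1$, and put $X=\sum_xX_x$ and $K_s=K+sX$. Let $E_s$ and $\Omega_s$ be the ground state energy and a ground state of $K_s$, and let $D_s=K_s-E_s$. Let $s_1\leq1$ be maximal such that $E_s$ is simple, with gap at least $g/2$, for all $s\in[0,s_1]$. On this interval we define $\calS_s$ and $\calI_s$ from $K_s$, with the filters for the gap $g/2$.

Let $U_s'=\i\,\calI_s(X)U_s$ with $U_0=1$. By Lemma \ref{lemma filters}, we may take $\Omega_s=U_s\Omega_0$, and
\[
\frac{\d}{\d s}U_s^*D_sU_s=U_s^*\big(X-E_s'+\i[K_s,\calI_s(X)]\big)U_s=\sum_xU_s^*\big(\calS_s(X_x)-\langle\Omega_s,X_x\Omega_s\rangle\big)U_s .
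\]
Each summand annihilates $\Omega_0$ and is quasi-local by \eqref{L3}. The stability of $K$ shows that the derivative is at least $-CD_0$. Hence
\begin{equation}\label{comparison}
U_s^*D_sU_s\geq(1-Cs)D_0,\qquad0\leq s\leq s_1 .
\end{equation}
Let $s_0=\min\{1,1/(4C)\}$. If $s_1<s_0$, then \eqref{comparison} gives a gap of at least $3g/4$ at $s_1$, which contradicts maximality. Thus $s_1\geq s_0$.

Finally, let $s\leq s_0$ and $B_x\Omega_s=0$. Then $U_s^*B_xU_s$ annihilates $\Omega_0$. By \eqref{stable} for $K$, \eqref{L3} and \eqref{comparison},
\[
\sum_xU_s^*B_xU_s\lesssim\sup_x\|B_x\|_{x,k_0}\,D_0\lesssim\sup_x\|B_x\|_{x,k_0}\,U_s^*D_sU_s .
\]
This is \eqref{stable} for $K_s$.
\end{proof}

\appendix

\section{The Locality Estimates}\label{appendix}

\begin{proof}[Proof of \eqref{L1}]
For the product, approximate both factors in $\A(x,\rho)$. For the commutator, let $\delta=|x-y|$ and normalize $\|A\|_{x,2k}=\|B\|_{y,2k}=1$. Even operators with disjoint supports commute. Approximating $A$ and $B$ in disjoint balls therefore gives $\|[A,B]\|\lesssim(1+\delta)^{-2k}$. This also bounds $\dist([A,B],\A(x,\rho))$, and it is sufficient when $\rho\leq2\delta$. When $\rho>2\delta$, approximate $A$ in $\A(x,\rho)$ and $B$ in $\A(y,\lfloor\rho/2\rfloor)\subset\A(x,\rho)$. The distance is then $\lesssim(1+\rho)^{-2k}$. In both cases it is $\lesssim(1+\delta)^{-k}(1+\rho)^{-k}$.
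\end{proof}

For the other two bounds we use two results of Nachtergaele, Sims and Young \cite[Sections 3 and 4]{NSY}. The first is the Lieb--Robinson bound for fermions. Let $\phi(\rho)=e^{-\mu\rho}(1+\rho)^{-p}$, with $\mu\geq0$ and $p\geq d+1$. Consider a Hamiltonian $\sum_{Z\subset\Lambda}\Phi(Z,s)$, where $\Phi(Z,s)$ is even, self-adjoint, supported in $Z$ and continuous in $s$. Assume that
\[
\sum_{Z\ni x,y}\|\Phi(Z,s)\|\leq J\phi(|x-y|)\qquad\text{for all }x,y .
\]
Let $\tau$ be its Heisenberg evolution between two times at distance $|s|$. If $A$ is even and supported in $Z$, and $B$ is supported in a disjoint set $Z'$, then
\[
\|[\tau(A),B]\|\leq C\|A\|\|B\|e^{CJ|s|}\sum_{x\in Z,\,y\in Z'}\phi(|x-y|),
\]
where $C$ depends only on $d$ and $p$. The second result is that there is a conditional expectation $\mathbb E_{x,\rho}$ from the even operators onto $\A(x,\rho)$ with the following property: $\|A-\mathbb E_{x,\rho}A\|$ is at most the supremum of $\|[A,B]\|$ over all $B$ of norm one that are supported outside the ball.

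Together they imply that, for $A\in\A(x,\rho)$,
\begin{equation}\label{LR}
\dist\big(\tau(A),\A(x,2\rho)\big)\lesssim\|A\|\,e^{CJ|s|-\mu\rho}(1+\rho)^{2d-p}.
\end{equation}

\begin{proof}[Proof of \eqref{L2}]
Take $\mu=1$ and $p=d+1$, so that $J\lesssim1$. If $\rho\geq2CJ|s|$, approximate $B$ in $\A(x,\rho)$ and apply \eqref{LR}. This gives $\dist(\tau_s(B),\A(x,2\rho))\lesssim(1+\rho)^{-k}\|B\|_{x,k}$. For smaller $\rho$, the distance is at most $\|B\|$, and $(1+\rho)^k\lesssim(1+|s|)^k$.
\end{proof}

\begin{proof}[Proof of \eqref{L3}]
Write $J_x=\sum_{\rho\geq0}(\mathbb E_{x,\rho}-\mathbb E_{x,\rho-1})J_x$, with $\mathbb E_{x,-1}=0$. The terms are supported in balls of radius $\rho$, and their norms decay faster than any power of $\rho$. Hence the Lieb--Robinson bound applies with $\mu=0$, $p=k+2d$ and $J\lesssim1$. Approximate $B$ in $\A(x,\rho)$ and apply \eqref{LR}.
\end{proof}

\end{document}
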